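\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{assumption}{Assumption A}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ovt}{\mathbin{\bar{\otimes}}}

\begin{document}

\title[Isomorphisms of Gaussian factors]{Isomorphisms of Gaussian ${\rm II_1}$ factors which come from orbit equivalences}
\author{Claude}
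\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi, \rho$ be faithful mixing orthogonal representations with stable spectral gap of two arbitrary countable groups, and assume that $\rho$ is not a direct sum of irreducible representations with finite multiplicities. We show that every stable isomorphism between the ${\rm II_1}$ factors of the associated Gaussian actions comes from a stable orbit equivalence. No approximation or rigidity property of the groups is needed. The main step is a local rigidity theorem for the Cartan subalgebra, which we prove by bootstrap percolation and which also holds for many non-mixing Gaussian actions and for algebraic actions.
\end{abstract}

\subjclass[2020]{Primary 46L36; 46L10. Secondary 37A20; 46L55}

\keywords{Cartan subalgebras; Gaussian actions; Deformation/rigidity; Spectral gap; Bootstrap percolation}

\maketitle

\section{Introduction}

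Starting with the work of Ozawa and Popa \cite{OP}, many group measure space factors $L^\infty(X) \rtimes \Gamma$ have been shown to remember the Cartan subalgebra $L^\infty(X)$, and hence the orbit equivalence relation. Most of these results put strong conditions on the group: weak amenability together with some form of negative curvature \cite{OP, PV1, PV2}, or a splitting as an amalgamated free product \cite{ioanaAFP}. Very recently, Zhao \cite{zhao} proved Popa's conjecture that the Bernoulli crossed product of {\it any} non-amenable group has a unique Cartan subalgebra. In particular, two such Bernoulli shifts with isomorphic factors are orbit equivalent, a consequence of the conjecture which had been pointed out in \cite{ioanaICM}.

The Bernoulli shift with diffuse base is the Gaussian action of the regular representation. For an orthogonal representation $\pi$ of $\Gamma$, write $\Gamma \curvearrowright X_\pi$ for its Gaussian action and $M_\pi = L^\infty(X_\pi) \rtimes \Gamma$. The corresponding problem for Gaussian actions is the following: if $\pi, \rho$ are faithful mixing representations with stable spectral gap, does every isomorphism $M_\pi \cong M_\rho$ come from an orbit equivalence? Extending work of Ioana \cite{ioanaT}, Boutonnet \cite{boutonnet} proved ${\rm W}^*$-superrigidity theorems which give a positive answer for ICC groups with property (T), and for certain representations of product groups. For general groups, we know of no earlier result beyond the Bernoulli case. The proof in \cite{zhao} relies on the independence of the coordinates, whereas a mixing Gaussian action may have singular spectrum and zero entropy.

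We solve this problem for all groups, as soon as one of the two representations is not admissible. Here, a representation is called {\it admissible} if it is a direct sum of irreducible representations, each occurring with finite multiplicity. On the other representation we need much less than mixing.

\begin{assumption}
Let $\Gamma$ be a countable group and let $\pi : \Gamma \to \mathcal{O}(H)$ be an orthogonal representation on a separable real Hilbert space such that:
\begin{enumerate}
\item $\pi$ has {\it stable spectral gap}, i.e.\ $\pi \otimes \pi$ does not have almost invariant vectors;
\item there is a unit vector $\xi \in H$ with $\inf_{g \neq e} \|\pi(g)\xi - \xi\| > 0$.
\end{enumerate}
\end{assumption}

Every faithful mixing representation satisfies $(2)$: by Baire's theorem some unit vector has trivial stabilizer, and any such vector will do. Condition $(2)$ also holds for any permutation representation in which some finite set has trivial pointwise stabilizer. Our main result reads as follows.

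\begin{theoremA}
Let $\pi$ satisfy Assumption A. Let $\rho$ be a faithful weakly mixing orthogonal representation of a countable group $\Lambda$, which contains a mixing subrepresentation that is not admissible. Let $t > 0$ and let $\Theta : M_\pi \to M_\rho^t$ be any $\ast$-isomorphism. Then $\Theta(L^\infty(X_\pi))$ is unitarily conjugate to $L^\infty(X_\rho)^t$. In particular the two Gaussian actions are stably orbit equivalent, and they are orbit equivalent if $t = 1$.
\end{theoremA}

Theorem A applies to every pair of faithful mixing representations with stable spectral gap, one of which has infinite multiplicity or has a non-zero part without irreducible subrepresentations. For a concrete example, let $\Gamma$ be any non-amenable group containing $\Z$, and induce to $\Gamma$ a mixing orthogonal representation of $\Z$ with singular spectrum. The resulting representation can play the role of both $\pi$ and $\rho$, and its Gaussian action is not a factor of a Bernoulli shift. By Gaboriau's theorem \cite{gaboriau}, in the situation of Theorem A the $\ell^2$-Betti numbers satisfy $\beta_n(\Lambda) = t \beta_n(\Gamma)$ for all $n$. In particular, if $\pi$ is faithful, mixing, not admissible and has stable spectral gap, then $M_\pi$ has trivial fundamental group whenever $0 < \beta_n(\Gamma) < \infty$ in some degree $n$.

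The proof follows a deformation/rigidity strategy and has two parts. Write $B = L^\infty(X_\pi)$ and $M = M_\pi$. First, we show that $B \subset M$ is {\it locally rigid}: if $\theta \in \Aut(M)$ is close to the identity on a certain finite set, then the whole unit ball of $\theta(B)$ is uniformly close to $B$ (see Theorem \ref{key}). This passage from pointwise to uniform control takes the place of property (T), or of the weak compactness of \cite{OP}. To prove it, we look at the joint spectral measure of $B$ and $\theta(B)$, a measure on a product $X \times Y$ of the kind which is also central in \cite{zhao}. Spectral gap makes its small subsets expand. As in bootstrap percolation on non-amenable graphs \cite{BPP}, we can then prune $X \times Y$ to a large set in which {\it every} point keeps most of its neighbors. On this set, $y$ determines $x$ within its $\Gamma$-orbit. Second, we apply local rigidity to the automorphisms of $M$ given by the commutant of $\rho$, and conclude with the mixing arguments of Popa \cite{popamal1} and Peterson \cite{peterson}.

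Both parts apply to other actions. Call a $\Gamma$-module $V$ {\it semiregular} if $V$ is a non-zero countable abelian group and $gv \neq v$ whenever $g \neq e$ and $v \neq 0$.

\begin{theoremB}
Theorem A remains true if one makes either or both of the following replacements.
\begin{enumerate}
\item Replace $\Gamma \curvearrowright X_\pi$ by the algebraic action $\Gamma \curvearrowright \widehat{V}$, where $\Gamma$ is any non-amenable countable group and $V$ is a semiregular $\Gamma$-module.
\item Replace $\Lambda \curvearrowright X_\rho$ by any free ergodic diagonal p.m.p.\ action $\Lambda \curvearrowright Y_0 \times Y_1^{\N}$, where $\Lambda$ is infinite and $\Lambda \curvearrowright Y_1$ is non-trivial and mixing.
\end{enumerate}
\end{theoremB}

For instance, let $V, W$ be semiregular modules over non-amenable groups $\Gamma, \Lambda$. If the group factors $L(V \rtimes \Gamma)$ and $L(W^{\oplus \N} \rtimes \Lambda)$ are isomorphic, then the dual actions are orbit equivalent.

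Two questions remain open. We do not prove that $L^\infty(X_\pi)$ is unique among {\it all} Cartan subalgebras of $M_\pi$, and Theorem A says nothing when $\pi$ and $\rho$ are both admissible. In the latter case, local rigidity still shows that the factor determines the equivalence relation up to countably many possibilities.

\begin{theoremC}
Let $\mathcal{C}$ be the class consisting of the Gaussian actions of representations satisfying Assumption A and of the algebraic actions in Theorem B$(1)$.
\begin{enumerate}
\item Up to unitary conjugacy, a ${\rm II_1}$ factor has at most countably many Cartan subalgebras coming from a decomposition as the crossed product of an action in $\mathcal{C}$.
\item If $\Gamma \curvearrowright X$ is in $\mathcal{C}$, the automorphisms which preserve $L^\infty(X)$ up to unitary conjugacy form an open subgroup of $\Aut(L^\infty(X) \rtimes \Gamma)$.
\end{enumerate}
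\end{theoremC}

Section \ref{preliminaries} collects background material. Local rigidity is established in Section \ref{local}, for an abstract class of actions. Theorems A, B and C are proven in the last three sections.

\section{Preliminaries}\label{preliminaries}

All Hilbert spaces are separable, von Neumann algebras have separable predual and probability spaces are standard. In a crossed product $L^\infty(X) \rtimes \Gamma$ we have $u_g f u_g^* = \sigma_g(f) = f \circ g^{-1}$. The normalizer of $C \subset M$ is denoted by $\mathcal{N}_M(C)$.

\subsection{Intertwining techniques}

We use the following combination of Theorem A.1 in \cite{popa2001} with Theorem 2.1 and Corollary 2.3 in \cite{popamal1}.

\begin{theo}[Popa]\label{intertwining}
Let $B, D$ be Cartan subalgebras of a ${\rm II_1}$ factor $M$ which are not unitarily conjugate. Then there is a sequence $(a_m)$ in $\mathcal{U}(B)$ such that $\|E_D(x a_m y)\|_2 \to 0$ for all $x, y \in M$.
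\end{theo}

The next lemma is a standard form of the argument in Section 3 of \cite{popamal1}.

\begin{lem}\label{mixing}
Let $\Lambda$ act in a trace-preserving way on abelian von Neumann algebras $A$ and $Q$, the action on $Q$ being mixing. Put $N_0 = A \rtimes \Lambda \subset N = (A \ovt Q) \rtimes \Lambda$. Let $(a_m), (c_m)$ be bounded sequences in $N_0$ such that $\|E_A(a_m u_\lambda^*)\|_2 \to 0$ for all $\lambda \in \Lambda$. Then
\begin{equation*}
\langle a_m x c_m, x' \rangle \to 0, \quad \forall x, x' \in L^2(N) \ominus L^2(N_0).
\end{equation*}
In particular, $\|x\|_2 \leq \limsup_m \|x - a_m x c_m\|_2$ for every such $x$.
\end{lem}

\begin{proof}
By linearity and density, we may take $x = qy$ and $x' = q'y'$, with $y, y' \in N_0$ and $q, q' \in Q$ of trace zero. Then $\langle a_m x c_m, x' \rangle = \tau(y'^* E_{N_0}(q'^* a_m q) y c_m)$, and
\begin{equation*}
\|E_{N_0}(q'^* a_m q)\|_2^2 = \sum_{\lambda \in \Lambda} |\tau(q'^* \sigma_\lambda(q))|^2 \, \|E_A(a_m u_\lambda^*)\|_2^2 \to 0.
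\end{equation*}
The last assertion follows from $\|x\|_2^2 = \lim_m \langle x - a_m x c_m, x \rangle$.
\end{proof}

\subsection{Gaussian actions}\label{gaussian}

We refer to \cite{PS} for details. Let $\pi : \Gamma \to \mathcal{O}(H)$ be an orthogonal representation. The $\sigma$-algebra of $X_\pi$ is generated by centered jointly Gaussian variables $\widehat{\xi}$, $\xi \in H$, with covariance $\langle \xi, \zeta \rangle$. They depend linearly on $\xi$ and satisfy
\begin{equation*}
\widehat{\xi}(gx) = \widehat{\pi(g)^{-1}\xi}(x).
\end{equation*}
The action is free if $\pi$ is faithful, ergodic if $\pi$ is weakly mixing, and mixing if $\pi$ is mixing. Direct sums of representations correspond to products of actions. Every $T \in \mathcal{O}(H)$ commuting with $\pi$ induces a $\Gamma$-equivariant automorphism $\theta_T$ of $L^\infty(X_\pi)$. If $T_j \to 0$ weakly, then $\tau(\theta_{T_j}(f) f') \to \tau(f)\tau(f')$ for all $f, f'$, as one checks on the functions $\exp(\sqrt{-1}\, \widehat{\xi})$.

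If $\pi$ has stable spectral gap, then its tensor product with any representation has no almost invariant vectors (see \cite{bekka} and Lemma 3.2 in \cite{popasup}). The representation of $\Gamma$ on $L^2(X_\pi) \ominus \C$ embeds in the complexification of $\pi \otimes \bigoplus_{k \geq 0} \pi^{\otimes k}$, so it has the same property.

\subsection{Joint spectral measures}\label{joint}

Let $B = L^\infty(X)$ and $C = L^\infty(Y)$ be unital abelian subalgebras of a tracial von Neumann algebra $(M, \tau)$. The left action of $B$ and the right action of $C$ on $L^2(M)$ commute. So there is a unique projection-valued Borel measure $P$ on $X \times Y$ such that
\begin{equation*}
P(E \times F)\zeta = 1_E \, \zeta \, 1_F, \quad \forall \zeta \in L^2(M).
\end{equation*}
Its values commute with left multiplication by $B$ and with right multiplication by $C' \cap M$. We have $P(E \times Y) = 0$ when $E \subset X$ is null. The probability measure $\nu(Z) = \|P(Z)1\|_2^2$ satisfies
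\begin{equation}\label{distance}
\int |b(x) - c(y)|^2 \, d\nu(x, y) = \|b - c\|_2^2, \quad \forall b \in B, \forall c \in C.
\end{equation}
Let $v \in \mathcal{N}_M(B)$ and $w \in \mathcal{N}_M(C)$. Choose Borel automorphisms $g$ of $X$ and $h$ of $Y$ with $v 1_E v^* = 1_{gE}$ and $w 1_F w^* = 1_{hF}$. By uniqueness of $P$, the unitary $V : \zeta \mapsto v \zeta w^*$ satisfies
\begin{equation}\label{covariance}
V P(Z) V^* = P((g \times h) Z)
\end{equation}
for all Borel sets $Z \subset X \times Y$.

\section{Local rigidity}\label{local}

\subsection{Separated actions}

Let $I$ be a finite set and $0 < c \leq 1$. A {\it $c$-tree} is a set $\mathcal{T}$ of finite words in the alphabet $I$ which contains the empty word, is closed under taking prefixes, and satisfies
\begin{equation*}
|\{ i \in I : \alpha i \in \mathcal{T} \}| \geq c |I|, \quad \forall \alpha \in \mathcal{T}.
\end{equation*}
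It contains words of every length. If $c + c' > 1$, the intersection of a $c$-tree and a $c'$-tree is a $(c + c' - 1)$-tree. Given a family $(g_i)_{i \in I}$ of transformations and a word $\alpha = i_1 \cdots i_k$, we write $g_\alpha = g_{i_k} \cdots g_{i_1}$.

Let $\Gamma \curvearrowright (X, \mu)$ be a p.m.p.\ action, $B = L^\infty(X)$ and $M = B \rtimes \Gamma$. Let $b \in \mathcal{U}(B)$ and $\eta > 0$. We say that a finite family $(g_i)_{i \in I}$ in $\Gamma$ is {\it $(b, \eta)$-separating} if for every $g \neq e$ and almost every $x \in X$, there is no $\frac45$-tree $\mathcal{T}$ such that
\begin{equation}\label{agree}
|b(g_\alpha x) - b(g_\alpha g x)| \leq \eta, \quad \forall \alpha \in \mathcal{T}.
\end{equation}
This property is preserved when $\eta$ decreases.

\begin{df}\label{separated}
The action $\Gamma \curvearrowright X$ is {\it separated} if there exist $b \in \mathcal{U}(B)$, $\kappa \geq 1$ and $s_1, \dots, s_n \in \Gamma$ with $s_1 = s_2 = e$ such that the following hold.
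\begin{enumerate}
\item The unitaries $v_1 = 1$, $v_2 = b$ and $v_j = u_{s_j}$, $3 \leq j \leq n$, satisfy
\begin{equation}\label{gap}
\|x - \tau(x)\|_2 \leq \kappa \max_j \|v_j x - x v_j\|_2, \quad \forall x \in L^2(M).
\end{equation}
\item For every large enough $l$, there is $\eta > 0$ such that the family $\mathbf{s}^l$ of all products $s_{j_1} \cdots s_{j_l}$, indexed by $\{1, \dots, n\}^l$, is $(b, \eta)$-separating.
\end{enumerate}
\end{df}

A separated action is ergodic by $(1)$ and free by $(2)$. Put
\begin{equation*}
\gamma = \left( 1 - \frac{1}{144 \kappa^4 n^2} \right)^{1/2} < 1.
\end{equation*}
If $\gamma^l \leq 1/80$ and $\mathbf{s}^l$ is $(b, \eta)$-separating, we call $(n, \kappa, l, \eta)$ {\it parameters} of the action. They can always be chosen rational.

\subsection{Perturbing the spectral gap}

We will replace the $v_j$ on the right-hand side by unitaries which are close to them in $\|\cdot\|_2$. This is not a small perturbation in operator norm. The gap survives thanks to a polar decomposition argument, of the kind used in \cite{connes76, jones}. Denote by $e_\C$ the projection of $L^2(M)$ onto $\C 1$.

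\begin{lem}\label{perturbation}
Assume $(\ref{gap})$. Let $w_1 = 1, w_2, \dots, w_n \in \mathcal{U}(M)$ satisfy $\|v_j - w_j\|_2 \leq \varepsilon \leq 1/(2\kappa)$. Define $T \in \mathbf{B}(L^2(M))$ by $Tx = \frac1n \sum_j v_j x w_j^*$. Then
\begin{equation*}
\|T^l - e_\C\| \leq \gamma^l + 2l\varepsilon, \quad \forall l \geq 1.
\end{equation*}
\end{lem}

\begin{proof}
Recall the Araki--Yamagami inequality \cite{AY}: $\| \, |x^*| - |y^*| \, \|_2 \leq \sqrt{2} \|x - y\|_2$ for $x, y \in L^2(M)$. In the tracial setting it holds because the absolute value is $1$-Lipschitz on the selfadjoint part of $L^2(\mathbf{M}_2(\C) \otimes M)$.

Let $x \in L^2(M)$ be a unit vector with $\tau(x) = 0$. Put $x_j = v_j x w_j^*$, $d = \max_j \|x_j - x\|_2$ and $h = |x^*|$. Since $|x_j^*| = v_j h v_j^*$, we have $\|v_j h v_j^* - h\|_2 \leq \sqrt{2} d$, so that $\|h - \tau(h)\|_2 \leq \sqrt{2}\kappa d$. Write $x = hu$ with $u \in \mathcal{U}(M)$, and put $y = \tau(h) u$. Then $\|y\|_\infty \leq 1$ and $\|x - y\|_2 \leq \sqrt{2} \kappa d$. It follows that
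\begin{equation*}
\|v_j y - y v_j\|_2 \leq \|v_j y - y w_j\|_2 + \varepsilon \leq d + 2\sqrt{2}\kappa d + \varepsilon.
\end{equation*}
Applying $(\ref{gap})$ to $y$, we get
\begin{equation*}
1 \leq \|x - y\|_2 + \|y - \tau(y)\|_2 \leq 6 \kappa^2 d + \kappa \varepsilon.
\end{equation*}
Hence $d \geq 1/(12\kappa^2)$. The $x_j$ are unit vectors and $x_1 = x$, so
\begin{equation*}
\|Tx\|_2^2 = 1 - \frac{1}{n^2} \sum_{j < k} \|x_j - x_k\|_2^2 \leq 1 - \frac{d^2}{n^2} \leq \gamma^2.
\end{equation*}
Thus the contraction $T_0 = e_\C + (1 - e_\C) T (1 - e_\C)$ satisfies $\|T_0^l - e_\C\| \leq \gamma^l$. Since $\|T1 - 1\|_2 \leq \varepsilon$ and $\|T^*1 - 1\|_2 \leq \varepsilon$, we have $\|T - T_0\| \leq 2\varepsilon$. Therefore $\|T^l - T_0^l\| \leq 2l\varepsilon$.
\end{proof}

\subsection{The key result}

All three theorems of the Introduction rest on the next statement.

\begin{theo}\label{key}
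Let $\Gamma \curvearrowright X$ be a separated action, with the notation of Definition $\ref{separated}$. For every $0 < \delta < 1$ there is $\varepsilon > 0$, depending only on $\delta$ and on the parameters $(n, \kappa, l, \eta)$, with the following property. Let $C \subset M$ be a unital abelian von Neumann subalgebra. Assume that there are $w_2 \in \mathcal{U}(C)$ and $w_3, \dots, w_n \in \mathcal{N}_M(C)$ such that $\|v_j - w_j\|_2 \leq \varepsilon$ for $2 \leq j \leq n$. Then
\begin{equation*}
\|a - E_B(a)\|_2 \leq \delta, \quad \forall a \in (C' \cap M)_1.
\end{equation*}
\end{theo}

\begin{proof}
Put $\delta_0 = \delta^2/7$, so that $\delta_0^2 \leq 1/40$. Choose $\varepsilon \leq 1/(2\kappa)$ such that
\begin{equation}\label{choice}
8 \varepsilon^2 / \eta^2 + 20 l \varepsilon \leq \delta_0^2.
\end{equation}
Put $w_1 = 1$ and define $T$ as in Lemma \ref{perturbation}. Then $\|T^l - e_\C\| \leq 1/40$.

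Write $C = L^\infty(Y)$, regard $c = w_2$ as a Borel function on $Y$, and let $P$ and $\nu$ be as in Subsection \ref{joint}. Put $I = \{1, \dots, n\}^l$. For $i = (j_1, \dots, j_l) \in I$, define
\begin{equation*}
g_i = s_{j_1} \cdots s_{j_l}, \qquad V_i \zeta = v_{j_1} \cdots v_{j_l} \, \zeta \, (w_{j_1} \cdots w_{j_l})^*.
\end{equation*}
Then $T^l$ is the average of the unitaries $V_i$, and $\|V_i 1 - 1\|_2 \leq l\varepsilon$. By $(\ref{covariance})$, we have $V_i P(Z) V_i^* = P(t_i Z)$, where $t_i = g_i \times h_i$ for some Borel automorphism $h_i$ of $Y$.

Define an increasing sequence of Borel subsets of $X \times Y$ by
\begin{eqnarray*}
Z_0 & = & \{ (x, y) : |b(x) - c(y)| > \eta/2 \}, \\
Z_{k + 1} & = & Z_0 \cup \{ \omega : |\{ i \in I : t_i \omega \in Z_k \}| > |I|/10 \}.
\end{eqnarray*}
Let $W$ be the complement of $\bigcup_k Z_k$.

\begin{claim}\label{large}
We have $\nu(W) \geq 1 - \delta_0^2$.
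\end{claim}

\begin{proof}[Proof of Claim $\ref{large}$]
Put $m_k = \nu(Z_k)$. We show by induction that $m_k \leq \delta_0^2$. By $(\ref{distance})$, we have $m_0 \leq 4\varepsilon^2/\eta^2 \leq \delta_0^2$. Assume that $m_k \leq \delta_0^2$, and put $Z' = Z_{k + 1} \setminus Z_0$. Then
\begin{eqnarray*}
\frac{\nu(Z')}{10} & \leq & \frac{1}{|I|} \sum_{i \in I} \nu(Z' \cap t_i^{-1} Z_k) \\
& = & \frac{1}{|I|} \sum_{i \in I} \langle P(Z_k) V_i 1, V_i P(Z') 1 \rangle \\
& \leq & |\langle P(Z_k) 1, T^l P(Z') 1 \rangle| + l\varepsilon \\
& \leq & m_k \nu(Z') + \frac{1}{40} \sqrt{m_k \nu(Z')} + l\varepsilon.
\end{eqnarray*}
Both $m_k$ and $\nu(Z')$ are at most $m_{k + 1}$, and $m_k \leq 1/40$. So the last line is at most $m_{k + 1}/20 + l\varepsilon$. Since $\nu(Z') = m_{k + 1} - m_0$, we obtain $m_{k + 1} \leq 2m_0 + 20 l \varepsilon$. By $(\ref{choice})$, this is at most $\delta_0^2$.
\end{proof}

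\begin{claim}\label{wandering}
For every $g \neq e$, we have $P(W) P((g \times \Id) W) = 0$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{wandering}$]
The set $I$ is finite and the $Z_k$ increase. So for every $\omega \in W$, at least $9|I|/10$ indices $i$ satisfy $t_i \omega \in W$. For $\omega = (x, y) \in W$, let $\mathcal{T}_\omega$ be the set of words $\alpha$ such that $t_\beta \omega \in W$ for every prefix $\beta$ of $\alpha$, including $\alpha$ itself. This is a $\frac{9}{10}$-tree. Since $W \cap Z_0 = \varnothing$, we have
\begin{equation*}
|b(g_\alpha x) - c(h_\alpha y)| \leq \eta/2, \quad \forall \alpha \in \mathcal{T}_\omega.
\end{equation*}
Assume that $(x, y)$ and $(gx, y)$ both belong to $W$. Then $(\ref{agree})$ holds on the $\frac45$-tree $\mathcal{T}_{(x, y)} \cap \mathcal{T}_{(gx, y)}$. Since $\mathbf{s}^l$ is $(b, \eta)$-separating, $x$ belongs to a null set which does not depend on $y$. So $W \cap (g \times \Id)W \subset E \times Y$ for some null set $E \subset X$, and the claim follows.
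\end{proof}

Put $\zeta = P(W)1$. By Claim \ref{large}, $\|1 - \zeta\|_2 \leq \delta_0$. Let $a \in (C' \cap M)_1$. The vector $\zeta a$ lies in the range of $P(W)$. For $f \in B$ and $g \in \Gamma$, the vector $f u_g \zeta$ lies in the range of $P((g \times \Id)W)$, by $(\ref{covariance})$. Hence Claim \ref{wandering} shows that the normal functional $x \mapsto \langle x \zeta, \zeta a \rangle$ vanishes on $B u_g$ for all $g \neq e$. It therefore vanishes on $\ker E_B$. For $x = a - E_B(a)$, we have $\|x\|_2 \leq 1$ and $\|x\|_\infty \leq 2$, so that
\begin{eqnarray*}
\|x\|_2^2 & = & \langle x, a \rangle - \langle x\zeta, \zeta a \rangle \\
& = & \langle x, (1 - \zeta) a \rangle + \langle x (1 - \zeta), \zeta a \rangle \ \leq \ 3 \delta_0 \ \leq \ \delta^2.
\end{eqnarray*}
This is the required estimate.
\end{proof}

\section{Isomorphisms between Gaussian factors}\label{result}

\subsection{Gaussian actions satisfying Assumption A are separated}

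We start with condition $(1)$ of Definition \ref{separated}.

\begin{lem}\label{fullness}
Let $\Gamma \curvearrowright X$ be a p.m.p.\ action such that no tensor product of $L^2(X) \ominus \C$ with a unitary representation has almost invariant vectors. Let $b \in \mathcal{U}(B)$ satisfy $r_0 = \inf_{g \neq e} \|b - \sigma_g(b)\|_2 > 0$. Then $(\ref{gap})$ holds for suitable $\kappa$ and $s_3, \dots, s_n$.
\end{lem}

\begin{proof}
The conjugation representation of $\Gamma$ on $L^2(M) \ominus \ell^2(\Gamma) = (L^2(X) \ominus \C) \otimes \ell^2(\Gamma)$ has no almost invariant vectors. So there are $s_3, \dots, s_n$ and $\kappa_0$ such that $\|z\|_2 \leq \kappa_0 \max_j \|[u_{s_j}, z]\|_2$ for all $z$ in this space. Let $x \in L^2(M)$, put $d = \max_j \|[v_j, x]\|_2$, and let $y = \sum_g y_g u_g$ be the projection of $x$ onto $\ell^2(\Gamma)$. Then $\|x - y\|_2 \leq \kappa_0 d$, and hence $\|[b, y]\|_2 \leq (1 + 2\kappa_0) d$. We conclude by observing that
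\begin{equation*}
\|[b, y]\|_2^2 = \sum_g |y_g|^2 \, \|b - \sigma_g(b)\|_2^2 \geq r_0^2 \, \|y - \tau(x)\|_2^2. \qedhere
\end{equation*}
\end{proof}

\begin{prop}\label{gaussianseparated}
If $\pi$ satisfies Assumption A, then $\Gamma \curvearrowright X_\pi$ is separated.
\end{prop}

\begin{proof}
Let $\xi$ be a unit vector with $r = \inf_{g \neq e} \|\pi(g)\xi - \xi\| > 0$, and put $b = \exp(\sqrt{-1}\, \widehat{\xi})$. For $g \neq e$ we have $\|b - \sigma_g(b)\|_2^2 \geq 2 - 2\exp(-r^2/2)$. By Subsection \ref{gaussian} and Lemma \ref{fullness}, we obtain $s_1 = s_2 = e, s_3, \dots, s_n$ for which $(\ref{gap})$ holds.

Put $U = \pi \otimes \pi$. It has no almost invariant vectors and $s_1 = e$, so after adding elements to the list we may assume that $\|\frac1n \sum_j U(s_j)\| < 1$. For every large enough $l$, the family $\mathbf{s}^l = (g_i)_{i \in I}$ then satisfies
\begin{equation*}
\|S\| \leq \frac{1}{40}, \quad \text{where } S = \frac{1}{|I|} \sum_{i \in I} U(g_i).
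\end{equation*}
Fix such an $l$. For a word $\alpha$, write $\xi_\alpha = \pi(g_\alpha)^{-1} \xi$. We write $|\alpha|$ for its length, and $\beta \leq \alpha$ if $\beta$ is one of its $|\alpha| + 1$ prefixes.

\begin{claim}\label{goodtree}
There is a $\frac{9}{10}$-tree $\mathcal{T}_0$ such that
\begin{equation*}
\Big\| \sum_{\beta \leq \alpha} \xi_\beta \otimes \xi_\beta \Big\|^2 \leq 5(|\alpha| + 1), \quad \forall \alpha \in \mathcal{T}_0.
\end{equation*}
\end{claim}

\begin{proof}[Proof of Claim $\ref{goodtree}$]
Put $\Xi = \xi \otimes \xi$ and $A_\alpha = U(g_\alpha) \sum_{\beta \leq \alpha} \xi_\beta \otimes \xi_\beta$. Then $A_\varnothing = \Xi$ and $A_{\alpha i} = U(g_i) A_\alpha + \Xi$. These vectors belong to the convex cone $\mathcal{K}$ generated by the $\zeta \otimes \zeta$, $\zeta \in H$. This cone is $U$-invariant, and any two of its elements have non-negative inner product. Consider the bounded linear functional
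\begin{equation*}
\varphi(A) = \sum_{k \geq 0} 20^k \langle S^k A, \Xi \rangle.
\end{equation*}
We have $\varphi(\Xi) \leq 2$. For $A \in \mathcal{K}$, we have $0 \leq \langle A, \Xi \rangle \leq \varphi(A)$ and $\varphi(SA) \leq \varphi(A)/20$. By Markov's inequality, for each $\alpha$ at least $9|I|/10$ indices $i$ satisfy
\begin{equation*}
\varphi(U(g_i) A_\alpha) \leq \varphi(A_\alpha)/2.
\end{equation*}
Let $\mathcal{T}_0$ be the tree of words obtained by making such a choice at every step. By induction, $\varphi(A_\alpha) \leq 4$ for all $\alpha \in \mathcal{T}_0$. So if $\alpha i \in \mathcal{T}_0$, then $\langle U(g_i) A_\alpha, \Xi \rangle \leq 2$, and $\|A_{\alpha i}\|^2 \leq \|A_\alpha\|^2 + 5$. The claim follows.
\end{proof}

Fix $g \neq e$ and put $\zeta_\beta = (1 - \pi(g)^{-1}) \xi_\beta$. Then
\begin{equation*}
|b(g_\beta x) - b(g_\beta g x)| = |\exp(\sqrt{-1}\, \widehat{\zeta}_\beta(x)) - 1|,
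\end{equation*}
and $\|\zeta_\beta\| = \|\xi - \pi(g_\beta g^{-1} g_\beta^{-1})\xi\| \geq r$.

Let $\alpha \in \mathcal{T}_0$ have length $k$. Run through its prefixes $\beta$ in order, and select $\zeta_\beta$ if its distance to the span of the previously selected vectors is at least $r/\sqrt{2}$. Let $m$ be the number of selected vectors, and let $f_1, \dots, f_m$ be an orthonormal basis of their span. Every $\beta \leq \alpha$ satisfies $\sum_j \langle \zeta_\beta, f_j \rangle^2 \geq r^2/2$. Using Claim \ref{goodtree} and $\|1 - \pi(g)^{-1}\| \leq 2$, we get
\begin{equation*}
\frac{(k + 1) r^2}{2} \leq \Big\langle \sum_{\beta \leq \alpha} \zeta_\beta \otimes \zeta_\beta, \sum_{j = 1}^m f_j \otimes f_j \Big\rangle \leq 4 \sqrt{5(k + 1)} \sqrt{m}.
\end{equation*}
Thus $m \geq (k + 1) r^4/320$.

A Gaussian variable of variance at least $r^2/2$, reduced modulo the period of $t \mapsto \exp(\sqrt{-1}\, t)$, has a density which is bounded in terms of $r$ only. Conditionally on the previously selected variables, each selected $\widehat{\zeta}_\beta$ is such a Gaussian variable. So there is a constant $K$, depending only on $r$, such that for all $\eta > 0$
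\begin{equation*}
\mu\{ x : |b(g_\beta x) - b(g_\beta g x)| \leq \eta, \ \forall \beta \leq \alpha \} \leq (K\eta)^m.
\end{equation*}
Choose $\eta$, independently of $g$, so that $|I| (K\eta)^{r^4/320} \leq 1/2$. Every $\frac45$-tree has a word of length $k$ in common with $\mathcal{T}_0$, and there are at most $|I|^k$ such words. Hence the points $x$ for which $(\ref{agree})$ holds on some $\frac45$-tree lie in a set of measure at most $2^{-k}$. Since $k$ is arbitrary, $\mathbf{s}^l$ is $(b, \eta)$-separating.
\end{proof}

\begin{rem}
In Proposition \ref{gaussianseparated}, condition $(2)$ of Assumption A cannot be weakened to faithfulness. Let $\Gamma_0$ be non-amenable and let $\pi$ be the permutation representation of $(\Z/2\Z) \wr \Gamma_0$ on $\Gamma_0 \times \Z/2\Z$. Then $M_\pi = (A \otimes \mathbf{M}_2(\C))^{\ovt \Gamma_0} \rtimes \Gamma_0$ with $A$ abelian, and $B$ corresponds to the diagonal matrices. Let $\theta$ act by $\Ad(1 \otimes u)$ in each coordinate, where $u$ is a small non-trivial rotation. Let $d_F \in B$ be the product of the matrices $\operatorname{diag}(1, -1)$ over a finite set $F \subset \Gamma_0$. Then $\|E_B(\theta(d_F))\|_2 \to 0$ as $|F| \to \infty$. So the conclusion of Theorem \ref{key} fails for $C = \theta(B)$, although $\theta \to \Id$ as $u \to 1$.
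\end{rem}

\subsection{Divisible actions}

We now isolate the property of the second action which provides the deformation.

\begin{df}
Let $\Lambda \curvearrowright Y$ be a p.m.p.\ action and $D = L^\infty(Y)$. The action is {\it divisible} if there are diffuse $\Lambda$-invariant von Neumann subalgebras $D_k, Q_k \subset D$, $k \geq 1$, such that:
\begin{enumerate}
\item the sequence $(D_k)$ increases and generates $D$;
\item $(D, \tau) = (D_k, \tau) \ovt (Q_k, \tau)$ and the action $\Lambda \curvearrowright Q_k$ is mixing;
\item for each $k$, there are $\Lambda$-equivariant trace-preserving automorphisms $\theta_j$ of $Q_k$ with $\lim_j \tau(\theta_j(q) q') = \tau(q)\tau(q')$ for all $q, q' \in Q_k$.
\end{enumerate}
\end{df}

\begin{theo}\label{global}
Let $\Gamma \curvearrowright X$ be separated and let $\Lambda \curvearrowright Y$ be free, ergodic and divisible. For every $t > 0$, any $\ast$-isomorphism $L^\infty(X) \rtimes \Gamma \to (L^\infty(Y) \rtimes \Lambda)^t$ sends $L^\infty(X)$ onto a unitary conjugate of $L^\infty(Y)^t$.
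\end{theo}

\begin{proof}
For a finite group $F$, the product action $\Lambda \times F \curvearrowright Y \times F$ is again free, ergodic and divisible: replace $D_k$ by $D_k \otimes \ell^\infty(F)$ and keep $Q_k$. So we may assume that $t \leq 1$. Put $N = D \rtimes \Lambda$ and $N_k = D_k \rtimes \Lambda$. Take a projection $p \in D_1$ of trace $t$, identify $M = B \rtimes \Gamma$ with $pNp$, and put $M_k = pN_kp$. We normalize the traces of the crossed products by $\Lambda$ so that $\tau(p) = 1$.

Assume by contradiction that $B$ and $Dp$ are not unitarily conjugate. Theorem \ref{intertwining} gives $a_m \in \mathcal{U}(B)$ such that
\begin{equation}\label{far}
\|E_D(a_m u_\lambda^*)\|_2 = \|E_{Dp}(a_m \, p u_\lambda^* p)\|_2 \to 0, \quad \forall \lambda \in \Lambda.
\end{equation}
Let $\varepsilon$ be given by Theorem \ref{key} for $\delta = 1/10$. Fix $k$ such that $\|v_i - E_{M_k}(v_i)\|_2 \leq \varepsilon/2$ for $i = 1, \dots, n$. Extend the automorphisms $\theta_j$ of $Q_k$ to automorphisms of $N$ which fix $N_k$ pointwise. They preserve $M$, and $\|\theta_j(v_i) - v_i\|_2 \leq \varepsilon$. We may therefore apply Theorem \ref{key} to $C = \theta_j(B)$. It shows that $\theta_j(a)$ is at distance at most $\delta$ from $B$, for every $a \in \mathcal{U}(B)$. Since $B$ is abelian,
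\begin{equation}\label{commute}
\|[\theta_j(a), a']\|_2 \leq 2\delta, \quad \forall a, a' \in \mathcal{U}(B), \forall j.
\end{equation}

{\bf First step: $B$ is uniformly close to $M_k$.} Put $\widetilde{N} = (D_k \ovt Q_k \ovt Q_k) \rtimes \Lambda$. Regard $N$ as a subalgebra of $\widetilde{N}$ using the first copy of $Q_k$, and let $\iota : N \to \widetilde{N}$ be the embedding which uses the second copy. Note that $E_N \circ \iota = E_{N_k}$. We have
\begin{equation}\label{moments}
\lim_j \tau(\theta_j(x_1) y_1 \theta_j(x_2) y_2) = \tau(\iota(x_1) y_1 \iota(x_2) y_2), \quad \forall x_1, x_2, y_1, y_2 \in N.
\end{equation}
Indeed, by Kaplansky's density theorem and linearity, we may assume that each of the four elements is an elementary tensor times some $u_\lambda$. Since $Q_k$ is abelian and $\theta_j$ is equivariant, the two products are then of the form $(d \otimes q' \theta_j(q)) u_\lambda$ and $(d \otimes q' \otimes q) u_\lambda$, with $d, q, q', \lambda$ independent of $j$. So $(\ref{moments})$ follows from the choice of the $\theta_j$.

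Let $a \in \mathcal{U}(B)$. Letting $j \to \infty$ in $(\ref{commute})$, we get $\|\iota(a) - a_m \iota(a) a_m^*\|_2 \leq 2\delta$ for every $m$. The same bound holds for $x = \iota(a) - E_N(\iota(a))$ in place of $\iota(a)$. By $(\ref{far})$ and Lemma \ref{mixing} for $N \subset \widetilde{N}$, we obtain $\|x\|_2 \leq 2\delta$. In other words,
\begin{equation}\label{close}
\|a - E_{M_k}(a)\|_2 \leq 2\delta, \quad \forall a \in \mathcal{U}(B).
\end{equation}

{\bf Second step: $\mathcal{N}_M(B)$ is uniformly close to $M_k$.} Let $u \in \mathcal{N}_M(B)$. Then $u = a_m u c_m$, where $c_m = u^* a_m^* u \in \mathcal{U}(B)$. Put $a'_m = E_{M_k}(a_m)$ and $c'_m = E_{M_k}(c_m)$. By $(\ref{close})$, we have $\|u - a'_m u c'_m\|_2 \leq 4\delta$. The same bound holds for $u - E_{M_k}(u)$ in place of $u$. The Fourier coefficients of $a'_m$ tend to $0$ by $(\ref{far})$. So Lemma \ref{mixing} for $N_k \subset N$ yields
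\begin{equation*}
\|u - E_{M_k}(u)\|_2 \leq 4\delta, \quad \forall u \in \mathcal{N}_M(B).
\end{equation*}

{\bf Third step: the contradiction.} In the basic construction $\langle M, e_{M_k} \rangle$, every $u \in \mathcal{U}(M)$ satisfies
\begin{equation*}
\|u e_{M_k} u^* - e_{M_k}\|_{2, \Tr} = \sqrt{2} \, \|u - E_{M_k}(u)\|_2.
\end{equation*}
Let $f$ be the element of minimal $\|\cdot\|_{2, \Tr}$ in the closed convex hull of $\{ u e_{M_k} u^* : u \in \mathcal{N}_M(B) \}$. Then $\|f - e_{M_k}\|_{2, \Tr} \leq 4\sqrt{2}\delta$. Moreover $f$ commutes with $\mathcal{N}_M(B)$, hence with $M$. It follows that $\|u - E_{M_k}(u)\|_2 \leq 8\delta < 1$ for all $u \in \mathcal{U}(M)$. This is false for $u = p \otimes q$, where $q$ is a unitary of trace zero in the diffuse algebra $Q_k$.
\end{proof}

\subsection{Proof of Theorem A}

The action $\Lambda \curvearrowright X_\rho$ is free and ergodic. By Proposition \ref{gaussianseparated} and Theorem \ref{global}, it suffices to show that it is divisible. Let $K$ be the space of $\rho$, and let $K_0 \subset K$ be an invariant subspace on which $\rho$ is mixing and not admissible.

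There is a non-zero atomless complete Boolean algebra of projections onto invariant subspaces of $K_0$. Indeed, assume first that the irreducible subspaces do not span $K_0$. Their orthogonal complement in $K_0$ has no irreducible subspace, and we take a maximal commuting family of invariant projections on it. Otherwise, some irreducible representation $K_1$ occurs with infinite multiplicity. Then $K_0$ contains $K_1 \otimes L^2_\R[0, 1]$, and we use the indicator functions on $[0, 1]$.

By separability, this Boolean algebra is isomorphic to the Lebesgue measure algebra. We get a projection-valued measure $R$ on $[0, 1]$, which commutes with $\rho$ and has the same null sets as Lebesgue measure, and whose values are projections onto subspaces of $K_0$. Put $p_k = R([0, 2^{-k}])$, so that $p_k$ decreases to $0$. Let $Q_k$ and $D_k$ be the Gaussian algebras of $p_k K$ and $(1 - p_k) K$. Conditions $(1)$ and $(2)$ of divisibility hold. Let $(r_j)$ be the Rademacher functions. The orthogonal transformations $T_j = \int_{[0, 2^{-k}]} r_j \, dR$ of $p_k K$ commute with $\rho$ and converge weakly to $0$. By Subsection \ref{gaussian}, the automorphisms $\theta_{T_j}$ satisfy condition $(3)$. \qed

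\section{Algebraic actions and infinite products}

\subsection{Algebraic actions are separated}

\begin{prop}\label{algebraic}
Let $\Gamma$ be non-amenable and let $V$ be a semiregular $\Gamma$-module. Then the action of $\Gamma$ on $X = \widehat{V}$, with Haar measure $\mu$, is separated.
\end{prop}

\begin{proof}
The representation $L^2(X) \ominus \C = \ell^2(V \setminus \{0\})$ is a multiple of the regular representation, and so is its tensor product with any unitary representation. Let $b$ be a non-trivial character of $X$. Then $\|b - \sigma_g(b)\|_2 = \sqrt{2}$ for $g \neq e$, so Lemma \ref{fullness} gives $(\ref{gap})$. Add elements to the list $(s_j)$ so that its average has norm less than $1$ in the regular representation. For every large enough $l$, the average of the family $\mathbf{s}^l = (g_i)_{i \in I}$ then has norm at most $1/5$ on $L^2(X) \ominus \C$.

The function $b$ is uniformly distributed on a non-trivial closed subgroup of the circle. So there is $\eta > 0$ with $\mu\{ |b - 1| \leq \eta \} \leq 1/2$. Let $Z$ be the set of $y \in X$ for which there is a $\frac45$-tree $\mathcal{T}$ with $|b(g_\alpha y) - 1| \leq \eta$ for all $\alpha \in \mathcal{T}$. The set of $\frac45$-trees is compact, so $Z$ is closed. Looking at the empty word, we see that $\mu(Z) \leq 1/2$. If $y \in Z$, then $g_i y \in Z$ for at least $4|I|/5$ indices $i$. Hence
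\begin{equation*}
\frac45 \mu(Z) \leq \frac{1}{|I|} \sum_{i \in I} \mu(Z \cap g_i^{-1} Z) \leq \mu(Z)^2 + \frac15 \mu(Z) \leq \frac{7}{10} \mu(Z),
\end{equation*}
and $\mu(Z) = 0$.

Let $g \neq e$. The endomorphism $x \mapsto x - gx$ of $X$ has injective dual. So it is onto and preserves $\mu$. If $(\ref{agree})$ holds on a $\frac45$-tree, then $x - gx \in Z$. This happens only on a null set.
\end{proof}

\subsection{Proof of Theorem B}

By Proposition \ref{algebraic} and Theorem \ref{global}, it remains to check that $\Lambda \curvearrowright Y_0 \times Y_1^{\N}$ is divisible. The space $Y_1$ has no atoms, since it carries a non-trivial mixing action of an infinite group. Let $D_k$ be the algebra of functions of $Y_0$ and of the first $k$ coordinates, and let $Q_k$ be the algebra of functions of the remaining coordinates. Index these remaining coordinates by $\Z$, and take for $\theta_j$ the $j$-th power of the shift. The three conditions of divisibility are then clear. \qed

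\section{${\rm II_1}$ factors have countably many separated decompositions}

\subsection{Proof of Theorem C}

All actions in $\mathcal{C}$ are separated, by Propositions \ref{gaussianseparated} and \ref{algebraic}. We prove both assertions for arbitrary separated actions. The first one is a separability argument in the spirit of \cite{connes80}.

Assume that a ${\rm II_1}$ factor $M$ has uncountably many pairwise non-conjugate Cartan subalgebras coming from separated actions. For each of them, choose unitaries $v_1, \dots, v_n \in M$ as in Definition \ref{separated}, together with rational parameters $(n, \kappa, l, \eta)$. Uncountably many of these decompositions have the same parameters. Let $\varepsilon$ be given by Theorem \ref{key} for these parameters and for $\delta = 1/2$. Since $L^2(M)^{\oplus n}$ is separable, two of these decompositions, with Cartan subalgebras $B$ and $C$, have tuples of unitaries which are $\varepsilon$-close in $\|\cdot\|_2$. Theorem \ref{key} gives $\|E_B(a)\|_2 \geq 1/2$ for all $a \in \mathcal{U}(C)$. By Theorem \ref{intertwining}, $B$ and $C$ are unitarily conjugate, a contradiction. This proves $(1)$.

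Now let $M = B \rtimes \Gamma$ for a separated action, and let $\varepsilon$ be given by Theorem \ref{key} for $\delta = 1/2$. If $\theta \in \Aut(M)$ satisfies $\|\theta(v_j) - v_j\|_2 \leq \varepsilon$ for all $j$, the same argument shows that $\theta(B)$ is unitarily conjugate to $B$. So the subgroup in $(2)$ contains a neighborhood of the identity, and is therefore open. \qed

\end{document}
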